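\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}

\begin{document}

\title[The Kupka--Smale Property for Parabolic Equations]{The Kupka--Smale Property for Semilinear Parabolic Equations and Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a bounded domain of any dimension, we show that a semilinear parabolic equation with generic nonlinearity has only hyperbolic equilibria, hyperbolic periodic orbits, and transverse connecting orbits. For scalar equations $u_t=\Delta u+f(x,u,\nabla u)$ this proves a conjecture of Brunovsk\'y, Joly, and Raugel. The result also holds for systems, including reaction--diffusion systems $u_t=D\Delta u+f(x,u)$. The main step is to prove that the nontrivial Floquet multipliers of every periodic orbit are generically simple and algebraically independent.
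\end{abstract}

\maketitle

\section{Introduction}

In this paper we extend the Kupka--Smale theorem to semilinear parabolic equations and systems in any number of space variables. The classical theorem \cite{Kupka,Peixoto,Smale} says that the equilibria and periodic orbits of a generic vector field are hyperbolic, and that their stable and unstable manifolds meet transversally. Its proof changes the vector field at will near one point of phase space. For a partial differential equation this cannot be done. The phase space has infinite dimension, and one may change only the nonlinearity, which is a function of finitely many variables.

For scalar equations on an interval, Henry \cite{Henry85} and Angenent \cite{Angenent} showed that transversality is automatic. On the circle, the Kupka--Smale theorem was proved by Joly and Raugel \cite{JR1,JR2}. These results depend on counting the zeros of solutions, a tool which is lost for systems and in higher dimension. In higher dimension, Brunovsk\'y and Pol\'a\v cik \cite{BrPo} treated the scalar equation $u_t=\Delta u+f(x,u)$, which is a gradient flow and has no periodic orbits. When $f$ also depends on $\nabla u$, periodic and chaotic motions occur (see \cite{Polacik}). For such scalar equations, Brunovsk\'y, Joly, and Raugel \cite{BJR} proved that orbits connecting hyperbolic equilibria or periodic orbits are generically transverse. They conjectured the full Kupka--Smale property (see also \cite{JR3}), but the generic hyperbolicity of periodic orbits remained open. We will prove their conjecture. We will also treat reaction--diffusion systems, for which we know of no earlier general result of this kind, even on an interval.

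To state the results, let $\Omega\subset\R^d$ be a bounded connected open set with $C^{2,\gamma}$ boundary, and let $D$ be a diagonal matrix with positive entries $D_1,\dots,D_N$. We study the equation
\begin{equation}\label{eq.main}
u_t=D\Delta u+f(x,Ju),\qquad u(x,t)\in\R^N,
\end{equation}
with homogeneous Dirichlet or Neumann boundary conditions, in either of two cases:
\[
\text{(A)}\quad N\geq1,\ Ju=(u,\nabla u);\qquad\qquad
\text{(B)}\quad N\geq2,\ Ju=u.
\]
The remaining case, $N=1$ and $Ju=u$, is the one considered in \cite{BrPo}. Let $\R^\nu$ be the space in which $Ju$ takes its values. For $2\leq r\leq\infty$ we set ${\mathcal F}^r=C^r(\overline\Omega\times\R^\nu;\R^N)$. We give this space either the topology of $C^r$ convergence on compact sets or the Whitney topology; it is a Baire space for both. Fix $p>\max(d,2)$ and $\frac12+\frac d{2p}<\alpha<1$, and let $X$ be the domain of $(1-D\Delta)^\alpha$ in $L^p(\Omega;\R^N)$. Then $X\subset C^1(\overline\Omega)$, and \eqref{eq.main} generates a local semiflow $S_f(t)$ on $X$ \cite{Henry}.

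First, we define hyperbolicity. An equilibrium is {\em hyperbolic} if the linearized operator has no spectrum on the imaginary axis. Periodic orbits are always understood to be nonconstant. If $u$ is periodic with least period $T$, its {\em multipliers} are the nonzero eigenvalues of the compact operator $M=dS_f(T)(u(0))$. A multiplier is {\em simple} if its algebraic multiplicity is one. The number $1$ is always a multiplier, with eigenvector $u_t(0)$; the others are called {\em nontrivial}. The orbit is {\em hyperbolic} if $1$ is simple and no other multiplier has modulus one.

Next, we define transversality. A {\em critical element} is an equilibrium or a periodic orbit. A {\em connecting orbit} is a solution defined for all $t$, neither constant nor periodic, which tends to critical elements $\Gamma^\pm$ as $t\to\pm\infty$. We allow $\Gamma^-=\Gamma^+$. Suppose that $\Gamma^\pm$ are hyperbolic, and transport the tangent space of the local unstable manifold of $\Gamma^-$ along the orbit to a large positive time. The orbit is {\em transverse} if this space and the tangent space of the local stable manifold of $\Gamma^+$ together span $X$.

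Our starting point is the method by which Borthwick and Perry \cite{BP}, building on Klopp and Zworski \cite{KZ} and Agmon \cite{Agmon}, proved that resonances are generically simple. If no localized perturbation splits an eigenvalue of a non-self-adjoint operator, then, whether or not there is a Jordan block, certain products of eigenfunctions must vanish. This contradicts unique continuation. We will apply this reasoning to $M$, and two obstacles arise.

The first is that the derivative of $\log|\mu|$, for a nonreal multiplier $\mu$, involves only the real part of such a product, and unique continuation does not prevent a sum of products from vanishing. We therefore pass to the second variation. Its kernel contains the parabolic Green's function, whose singularity allows us to separate the terms of the sum. This step is similar in spirit to the work of Greilhuber and Kepplinger \cite{GK} on quadratic relations among Laplace eigenfunctions.

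The second is that a change of $f$ is localized in $(x,t)$ only where the map $(x,t)\mapsto(x,Ju(x,t))$ is injective. For scalar equations, injectivity results of this kind are proved in \cite{BJR} by a study of singular nodal sets (compare also \cite{FHS}). In case (B) we obtain injectivity for a dense set of $f$ by counting jets, much as one shows that a generic metric has no totally geodesic submanifolds (see \cite{LP}).

The main theorem is the following.

\begin{theorem}\label{thm.ks}
In each of the cases {\rm(A)} and {\rm(B)}, and for $2\leq r\leq\infty$, there is a residual set of $f\in{\mathcal F}^r$ for which all equilibria and periodic orbits of \eqref{eq.main} are hyperbolic and all connecting orbits are transverse.
\end{theorem}

For periodic orbits we obtain considerably more than hyperbolicity.

\begin{theorem}\label{thm.simple}
Under the same hypotheses, there is a residual set of $f\in{\mathcal F}^r$ such that, for every periodic orbit of \eqref{eq.main}, all multipliers are simple and the nontrivial multipliers are algebraically independent over ${\mathbb Q}$.
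\end{theorem}

No growth or dissipativity condition is imposed on $f$. The dependence of $f$ on $x$ is used throughout, and we make no claim about nonlinearities independent of $x$.

The plan of the paper is as follows. Section \ref{sec.linear} collects facts about the linearized equation and its Green's function. In section \ref{sec.local} we construct perturbations of $f$ that act on a small part of a given orbit. Section \ref{sec.perturb} contains the second variation argument, and in section \ref{sec.generic} we use it to split and move the multipliers of a single orbit. Theorems \ref{thm.ks} and \ref{thm.simple} are proved in section \ref{sec.proofs}.

Throughout, a {\em box} is the product of an open ball in $\Omega$ and an open time interval. We write $\eta$ for the variable in $\R^\nu$, so that $\eta_1$ corresponds to $u_1$, and we set $ju(x,t)=(x,Ju(x,t))$. For a critical element $\Gamma$, the image of this map, with $x\in\overline\Omega$, is a compact set $j\Gamma$. The pairing $\langle\,\cdot\,,\cdot\,\rangle$ is bilinear, a star denotes the transpose, and spaces are complexified when spectra are discussed. Until the last paragraph of the paper, ${\mathcal F}^r$ carries the topology of convergence on compact sets, which is separable and metrizable.

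\section{The Linearized Equation and its Green's Function}\label{sec.linear}

We use the following standard properties of the semiflow (see \cite{Henry}, Chapter 3). For $t>0$, $S_f(t)z$ is jointly $C^1$ in $(t,z,f)$, where $f$ is measured in the $C^2$ norm on a large compact set. It is $C^\infty$ when $f$ ranges over a finite-dimensional affine family of smooth maps. Solutions that are uniformly bounded on $[0,\delta]$ lie in a compact subset of $X$ at time $\delta$, locally uniformly in $f$. If $f$ is smooth, solutions are smooth for $x\in\Omega$. Finally, $S_f(t)$ is injective, by backward uniqueness \cite{BT}.

We also need weak unique continuation.

\begin{theorem}\label{thm.uc}
Let $I$ be an open interval, and let $v$ be a smooth $\C^N$-valued function on $\Omega\times I$. Suppose that, for one choice of sign, an estimate
\[
|v_t\pm D\Delta v|\leq c\,(|v|+|\nabla v|)
\]
holds on each compact subset. If $v$ vanishes on a box $B\times I$, then $v$ vanishes on $\Omega\times I$.
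\end{theorem}

For $N=1$ see \cite{SS,Yamamoto}. The proof uses a Carleman estimate which controls $v$ and $\nabla v$. The weight in \cite{Yamamoto}, Section 3, serves simultaneously for all the operators $\partial_t\pm D_a\Delta$ once its parameters are large. Adding the estimates for the components therefore gives the same proof for $N>1$.

Now consider a linear equation
\begin{equation}\label{eq.linear}
v_t=L(t)v,\qquad L(t)v=D\Delta v+A(x,t)Jv,
\end{equation}
where $A$ is bounded, uniformly Lipschitz in $t$, and smooth in $\Omega\times\R$. For smooth $f$, the linearization of \eqref{eq.main} along a periodic or connecting orbit has this form. Let $E(t,s)$, $t\geq s$, be the evolution operator on $L^p$. On bounded time intervals it satisfies
\begin{equation}\label{eq.smoothing}
\|E(t,s)\|_{L^p\to X}\leq c\,(t-s)^{-\alpha}
\end{equation}
(see \cite{Henry}, Section 7.1). If $\ell\in X^*$, then $\psi(t)=E(\tau,t)^*\ell$ solves the transposed equation for $t<\tau$. By interior regularity, both $E(t,s)\varphi$ and $\psi(t)$ are smooth for $x\in\Omega$ and $s<t<\tau$, with derivatives locally bounded in terms of $\|\varphi\|$ and $\|\ell\|$. Theorem \ref{thm.uc} applies to both.

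Let $G(x,t;y,s)$ be the matrix kernel of $E(t,s)$, extended by zero for $t\leq s$. Let $H(z)$ be the diagonal matrix with entries $(4\pi D_a)^{-d/2}\exp(-|z|^2/4D_a)$.

\begin{lemma}\label{lem.green}
The kernel $G$ is smooth on $(\Omega\times\R)^2$ away from the diagonal $(x,t)=(y,s)$. For $y\in\Omega$, $z\in\R^d$, and any multi-index $\delta$ with $|\delta|\leq1$,
\[
\lim_{h\downarrow0}h^{(d+|\delta|)/2}\,(\partial_x^\delta G)(y+h^{1/2}z,s+h;y,s)=\partial^\delta H(z).
\]
\end{lemma}

\begin{proof}
Choose $\chi\in C_0^\infty(\Omega)$ equal to one near $y$. Extend $A$ from a neighborhood of the support of $\chi$ to a smooth coefficient on $\R^d\times\R$ with compact support in $x$. The fundamental solution $G_0$ of the resulting system has both properties by the Levi construction (see \cite{Friedman}, Chapter 9). Indeed, its leading term is the kernel of $e^{(t-s)D\Delta}$, and the remainder gains a factor $(t-s)^{1/2}$. By Duhamel's formula,
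\[
G(\cdot,t;y,s)=\chi G_0(\cdot,t;y,s)+\int_s^tE(t,t')\,[L(t'),\chi]\,G_0(\cdot,t';y,s)\,dt'.
\]
The commutator is supported away from $y$. Hence the source term is smooth in all variables and vanishes for $t'\leq s$, and the integral is smooth by interior regularity.
\end{proof}

\section{Perturbations Localized along an Orbit}\label{sec.local}

We call a smooth $f$ {\em admissible} if the following statements hold for all smooth solutions $u$ and $v$ of the differential equation \eqref{eq.main} on open subsets of $\Omega\times\R$.
\begin{enumerate}
\item[(a)] If $Jv(x,s)=(Ju)(x,\sigma(x,s))$ for a smooth function $\sigma$, and $v_s$ is nowhere zero, then $\sigma(x,s)-s$ is locally constant.
\item[(b)] If $u_t$ is nowhere zero, $\theta$ is a smooth scalar function, $\theta u_t$ solves the linearized equation along $u$, and $J(\theta u_t)=\theta Ju_t$, then $\theta$ is locally constant.
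\end{enumerate}

\begin{proposition}\label{prop.admissible}
Admissible maps are dense in ${\mathcal F}^r$.
\end{proposition}

\begin{proof}
In (b) we may take $\theta$ real. In (a) we have $v_s=\sigma_su_t$, so $\sigma_s$ and $u_t$ are nonzero. It is enough to prove that $\nabla\sigma=0$ and $\nabla\theta=0$. For then, in (a), $\Delta v=\Delta u$ at corresponding points, and the equation gives $\sigma_s=1$. In (b), the linearized equation reduces to $\theta_tu_t=0$.

In case (A), the gradient components of the hypotheses give $u_t\otimes\nabla\sigma=0$ and $u_t\otimes\nabla\theta=0$. Thus every smooth $f$ is admissible.

In case (B), suppose that (a) or (b) fails, and put $w=u_t$. Subtracting the equations for $u$ and $v$, or those for $w$ and $\theta w$, we obtain respectively
\begin{align}
(\sigma_s-1)w&=D\left(2\nabla\sigma\cdot\nabla w+|\nabla\sigma|^2w_t+(\Delta\sigma)w\right),\label{eq.sigma}\\
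\theta_tw&=D\left(2\nabla\theta\cdot\nabla w+(\Delta\theta)w\right).\label{eq.theta}
\end{align}
In \eqref{eq.sigma} the coefficients are regarded as functions of $(x,t)$ by inverting $t=\sigma(x,s)$. There is a point at which some $\partial_{x_i}\sigma$, respectively $\partial_{x_i}\theta$, is nonzero. We translate time so that this point is $(x_0,0)$ and $\sigma(x_0,0)=0$, and we take $i=1$ to fix notation. Call the $k$-jet of $f$ at $(x_0,u(x_0,0))$ {\em exceptional} if it arises in this way.

We count the exceptional jets. Put $n_k=\binom{k+d+1}{d+1}$, and let ${\mathcal Q}_k$ be the space of $\R^N$-valued polynomials in $(x,\eta)$ of degree at most $k$. Neither \eqref{eq.sigma} nor \eqref{eq.theta} involves $f$, and each can be solved for $\partial_{x_1}\partial_tu$. By induction on the number of $x_1$-derivatives, the $(k+2)$-jet of $u$ at $(x_0,0)$ is a smooth function of the following data:
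\begin{itemize}
\item the $(k+2)$-jet of the scalar function $\sigma$ or $\theta$, which has at most $n_{k+2}$ parameters;
\item the derivatives of $u$ of order at most $k+2$ which contain no $\partial_{x_1}$ or contain no $\partial_t$, of which there are $O(k^d)$.
\end{itemize}
The identity $f(x,u)=u_t-D\Delta u$ then prescribes the $k$-jet of $f\circ ju$. Since $u_t\neq0$, the map $ju$ is an immersion, so pullback by $ju$ is surjective on $k$-jets. The $k$-jet of $f$ is therefore confined to an affine subspace of codimension $Nn_k$, depending smoothly on the data. Letting $x_0$ vary as well, we see that the exceptional jets lie in the smooth images of finitely many manifolds of dimension at most
\[
\dim{\mathcal Q}_k-Nn_k+n_{k+2}+O(k^d).
\]
As $N\geq2$ and $n_k\sim k^{d+1}/(d+1)!$, we can fix $k$ so that this is less than $\dim{\mathcal Q}_k$.

Now let $f$ be any smooth map. To a $k$-jet at a point, associate the unique $q\in{\mathcal Q}_k$ for which $f+q$ has that jet at that point. This assignment is smooth, so it sends the exceptional jets to a null set. Hence $f+q$ is admissible for almost every $q\in{\mathcal Q}_k$.
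\end{proof}

In the next statement, time ranges over ${\mathbb T}=\R/T{\mathbb Z}$ for an orbit of least period $T$, and over ${\mathbb T}=\R$ for a connecting orbit. In the periodic case, all references to $\Gamma^\pm$ should be omitted.

\begin{proposition}\label{prop.box}
Let $f$ be admissible, let $u$ be a periodic or connecting orbit, and let $I_0\subset{\mathbb T}$ be an open interval. After renumbering the components of $u$, there are a box $Q\subset\Omega\times I_0$ and an open set $O\subset\Omega\times\R^\nu$ such that
\[
\partial_tu_1\neq0\ \text{ on }Q,\qquad (ju)^{-1}(O)=Q,\qquad O\cap j\Gamma^\pm=\emptyset.
\]
\end{proposition}

\begin{proof}
By minimality of the period, or by backward uniqueness, $t\mapsto u(t)$ is injective on ${\mathbb T}$ and avoids $\Gamma^\pm$ and all equilibria. In particular some component of $u_t$, say the first, is nowhere zero on a box $B_1\times I_1\subset\Omega\times I_0$.

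Let $v$ be a solution and $I'$ a compact interval such that either $v=u$ and $I'\subset{\mathbb T}\setminus I_1$, or $v$ parametrizes $\Gamma^+$ or $\Gamma^-$. We claim that the relatively closed set
\[
\Sigma=\{(x,t)\in B_1\times I_1:\ Ju(x,t)=Jv(x,s)\text{ for some }s\in I'\}
\]
has empty interior. Suppose not. Since $u_1$ is strictly monotone in $t$, Sard's theorem gives an interior point $(x,t)$ of $\Sigma$ such that $u_1(x,t)$ is a regular value of $v_1(x,\cdot)$. This value has finitely many preimages in $I'$. The implicit function theorem continues them to smooth solutions $\sigma_1,\dots,\sigma_m$ of
\[
v_1(x',\sigma(x',t'))=u_1(x',t').
\]
A neighborhood of $(x,t)$ is covered by the finitely many closed sets on which $\sigma_i\in I'$ and $Ju(x',t')=(Jv)(x',\sigma_i)$. One of these sets contains a box. By (a), we have $u(x',t')=v(x',t'+c)$ on that box, with $t'+c\in I'$. Theorem \ref{thm.uc}, applied to the difference, gives $u(t')=v(t'+c)$. This contradicts the first sentence of the proof, and the claim follows.

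Countably many pairs $(v,I')$ exhaust the set
\[
\Lambda=ju\left(\overline\Omega\times({\mathbb T}\setminus I_1)\right)\cup j\Gamma^-\cup j\Gamma^+.
\]
By Baire's theorem, $ju$ maps some point of $B_1\times I_1$ outside $\Lambda$. The set $\Lambda$ is compact, since a connecting orbit tends to $\Gamma^\pm$ in $C^1(\overline\Omega)$. Hence there is a box $Q=B\times I\subset B_1\times I_1$ with $ju(Q)\cap\Lambda=\emptyset$. The set
\[
O=\{(x,\eta):x\in B,\ \eta_1\in u_1(x,I)\}\setminus\Lambda
\]
has the required properties, because $u_1(x,\cdot)$ is injective on $I_1$.
\end{proof}

On $O$ we define a smooth function $\hat t(x,\eta)\in I$ by $u_1(x,\hat t\,)=\eta_1$. Fix a box $Q'$ with compact closure in $Q$, and a function $\kappa\in C_0^\infty(O)$ equal to one near $ju(\overline{Q'})$. We will use two kinds of perturbation.

For $h\in C_0^\infty(Q';\R^N)$, the map
\begin{equation}\label{eq.gh}
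g^h(x,\eta)=\kappa(x,\eta)\,h(x,\hat t\,)
\qquad\text{satisfies}\qquad g^h\circ ju=h.
\end{equation}

Next, let ${\mathcal B}$ be the Fr\'echet space of smooth real $N\times\nu$ matrix functions supported in $\overline{Q'}$. For $\beta\in{\mathcal B}$ put
\[
g_\beta(x,\eta)=\kappa(x,\eta)\,\beta(x,\hat t\,)\left(\eta-Ju(x,\hat t\,)\right).
\]
This map depends continuously on $\beta$, and $g_\beta\circ ju=0$. Thus $u$ is still a solution when $f$ is replaced by $f+g_\beta$. With $w=u_t$, differentiation in $\eta$ shows that the linearized operator $L(t)$ is replaced by
\begin{equation}\label{eq.Y}
L(t)+\beta Y,\qquad\text{where}\quad Yv=Jv-\frac{v_1}{w_1}\,Jw\quad\text{on }Q.
\end{equation}
Note that $Yw=0$.

\section{Perturbation Theory of Floquet Multipliers}\label{sec.perturb}

In this section and the next, $f$ is admissible and $u$ is a periodic orbit of least period $T$. We apply Proposition \ref{prop.box} with $I_0=(0,T)$. Let $M_\beta$ be the evolution operator of \eqref{eq.Y} from time $0$ to time $T$, acting on $L^p$. It maps $L^p$ into $X$. Its nonzero eigenvalues are therefore the multipliers of $u$ for the nonlinearity $f+g_\beta$, with the same multiplicities.

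Fix $\beta_0\in{\mathcal B}$, write $M=M_{\beta_0}$, and let $E$ and $G$ be the evolution operator and Green's function of $L(t)+\beta_0Y$. By \eqref{eq.smoothing}, the iterated Duhamel series for $M_{\beta_0+\beta}$ converges in operator norm. Thus $M_{\beta_0+\beta}$ is analytic in $\beta$, with first variation
\[
\dot M[\beta]=\int_0^TE(T,t)\,\beta(t)\,YE(t,0)\,dt
=\sum_{a,i}\int_{Q'}\beta_{ai}(x,t)\,k_{ai}(x,t)\,dx\,dt.
\]
Here $k_{ai}(x,t)$ is the operator on $L^p$ defined by
\[
\langle\ell,k_{ai}(x,t)\varphi\rangle=(E(T,t)^*\ell)_a(x)\,(YE(t,0)\varphi)_i(x).
\]
By interior regularity, $k_{ai}$ is a smooth function on $Q'$ with values in the bounded operators. If $\beta$ is supported at strictly later times than $\beta'$, the mixed second variation is
\begin{equation}\label{eq.second}
\ddot M[\beta,\beta']=\iint_{s<t}E(T,t)\,\beta(t)\,YE(t,s)\,\beta'(s)\,YE(s,0)\,ds\,dt.
\end{equation}

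\begin{proposition}\label{prop.key}
Let $\Pi$ be the Riesz projection of $M$ for a finite set of nontrivial multipliers. Let $\Phi$ be a holomorphic function on a neighborhood of $M$ in the bounded operators on $L^p$. Suppose that its derivative at $M$ is $B\mapsto\Tr(CB)$, where $C=\Pi C\Pi\neq0$. Then $\beta\mapsto\Phi(M_\beta)$ is not constant on any neighborhood of $\beta_0$.
\end{proposition}

\begin{proof}
Write $C=\sum_{j=1}^m\langle\ell_j,\cdot\,\rangle\varphi_j^0$ with $m\geq1$, where the $\varphi_j^0\in\Ran\Pi$ are linearly independent and so are the $\ell_j\in\Ran\Pi^*$. Set $\varphi_j(s)=E(s,0)\varphi_j^0$ and $\psi_j(t)=E(T,t)^*\ell_j$. Define smooth functions on $Q'\times Q'$ by
\[
K_{al}(x,t;y,s)=\sum_{j=1}^m\psi_{j,a}(x,t)\,(Y\varphi_j)_l(y,s).
\]

Suppose that $\Phi(M_\beta)$ is constant near $\beta_0$. Then, for all $\beta,\beta'\in{\mathcal B}$,
\[
\Tr\left(C\ddot M[\beta,\beta']\right)+\Phi''(M)\left(\dot M[\beta],\dot M[\beta']\right)=0.
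\]
The second term has the kernel
\[
R_{aibl}(x,t;y,s)=\Phi''(M)\left(k_{ai}(x,t),k_{bl}(y,s)\right),
\]
which is smooth on all of $Q'\times Q'$. The entries $\beta_{ai}$ and $\beta'_{bl}$ are arbitrary test functions. Hence \eqref{eq.second} gives, for every choice of the four indices,
\begin{equation}\label{eq.kernel}
(YG)_{ib}\,K_{al}+R_{aibl}=0\qquad\text{on }(Q'\times Q')\cap\{t>s\},
\end{equation}
where $Y$ acts in the variables $(x,t)$.

We first show that $K$ vanishes to infinite order on the diagonal. By Lemma \ref{lem.green}, $YG$ vanishes to infinite order at points with $t=s$ and $x\neq y$. By \eqref{eq.kernel}, so does $R$. Since $R$ is smooth, it vanishes to infinite order on the whole hypersurface $t=s$. Thus $R=O(|t-s|^\infty)$, locally uniformly.

On the other hand, some entry of $YG$ is large at $(y+h^{1/2}z,s+h;y,s)$ as $h\downarrow0$, provided that $z_1\neq0$. In case (A), take $b=1$ and the component
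\[
(Yv)_i=\partial_{x_1}v_1-\frac{v_1}{w_1}\,\partial_{x_1}w_1.
\]
Then $h^{(d+1)/2}(YG)_{ib}\to\partial_{z_1}H_{11}(z)\neq0$. In case (B), take $b=2$ and $(Yv)_i=v_2-v_1w_2/w_1$. Then $h^{d/2}(YG)_{ib}\to H_{22}(z)\neq0$. In either case, \eqref{eq.kernel} shows that
\[
K_{al}(y+h^{1/2}z,s+h;y,s)=O(h^\infty)
\]
for all $a$ and $l$. The coefficient of $h^{n/2}$ in the Taylor expansion of the left side is
\[
\sum_{|\delta|+2k=n}\frac{z^\delta}{\delta!\,k!}\,(\partial_x^\delta\partial_t^kK_{al})(y,s;y,s).
\]
This polynomial in $z$ vanishes for $z_1\neq0$, so all of its coefficients vanish. That is,
\begin{equation}\label{eq.flat}
\sum_{j=1}^m(\partial_x^\delta\partial_t^k\psi_{j,a})\,Y\varphi_j=0\quad\text{on }Q',\qquad\text{for all }\delta,k,a.
\end{equation}

We next separate the terms of this sum. At each point of $Q'$, let $V\subset\C^m$ be the span of all the vectors $(\partial_x^\delta\partial_t^k\psi_{j,a})_{j=1}^m$. Choose a point where $\dim V$ is maximal. On a small box $Q''$ about it, $V$ is a smooth bundle with a frame consisting of some of these vectors. The derivatives of the frame again lie in $V$, so $V$ is constant on $Q''$.

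If $V\neq\C^m$, a nontrivial combination $\sum c_j\psi_j$ vanishes on $Q''$. By Theorem \ref{thm.uc} it vanishes on all of $\Omega$ at some time $t\in(0,T)$. Applying $E(t,0)^*$ gives $M^*\sum c_j\ell_j=0$. This is impossible, since $M^*$ is injective on $\Ran\Pi^*$. Therefore $V=\C^m$, and \eqref{eq.flat} gives $Y\varphi_1=0$ on $Q''$.

It follows that $J\varphi_1=\theta Jw$ on $Q''$ for a smooth function $\theta$. It also follows that the term $\beta_0Y\varphi_1$ vanishes there, so $\varphi_1=\theta w$ solves the linearized equation for $f$ itself on $Q''$. By property (b), $\theta$ is constant. Now $\varphi_1-\theta w$ solves the equation with operator $L(t)+\beta_0Y$ and vanishes on $Q''$. By Theorem \ref{thm.uc} and forward uniqueness, it vanishes at time $T$. Thus $M\varphi_1^0=\theta w(0)$. But $\Pi w(0)=0$, because $Mw(0)=w(0)$. Applying $\Pi$ gives $M\varphi_1^0=0$, and hence $\varphi_1^0=0$, a contradiction.
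\end{proof}

\section{Generic Simplicity of Multipliers}\label{sec.generic}

Enumerate the nonzero polynomials with integer coefficients, in any finite number of variables, as $P_1,P_2,\dots$. We say that a periodic orbit has {\em property $(S_n)$} if its multipliers of modulus at least $1/n$ are simple, and none of $P_1,\dots,P_n$ vanishes at a tuple of distinct nontrivial multipliers of modulus at least $1/n$. By continuity of isolated parts of the spectrum \cite{Kato}, this property survives small changes of the nonlinearity, the orbit, and its least period.

\begin{proposition}\label{prop.split}
Let $f$ be admissible, and let $u$ be a periodic orbit for which the multiplier $1$ is simple. For each $n$ there are arbitrarily small $\beta\in{\mathcal B}$ such that $u$ has property $(S_n)$ as an orbit for $f+g_\beta$.
\end{proposition}

\begin{proof}
We use the alternative of \cite{BP}, Section 5, with Proposition \ref{prop.key} in place of the first variation. Choose $\rho\in(0,1/n)$ so that $M_0$ has no eigenvalue of modulus $\rho$. Let ${\mathcal U}$ be a convex open neighborhood of $0$ in ${\mathcal B}$, so small that this remains true and the multiplier $1$ remains simple. The total multiplicity in $|\mu|>\rho$ is then constant on ${\mathcal U}$. Choose $\beta_1\in{\mathcal U}$ to maximize the number of distinct multipliers in $|\mu|>\rho$. On an open neighborhood ${\mathcal U}_1\subset{\mathcal U}$ of $\beta_1$, none of these multipliers can split.

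Suppose that one of them has multiplicity $m\geq2$. It is necessarily nontrivial. For an operator $B$ near $M_{\beta_1}$, let $\Pi(B)$ be the Riesz projection for a small circle about this multiplier, and set
\[
\mu(B)=\frac1m\Tr(B\,\Pi(B)),\qquad {\mathcal N}(B)=(B-\mu(B))\,\Pi(B).
\]
These are holomorphic in $B$. After shrinking ${\mathcal U}_1$, the operator ${\mathcal N}(M_\beta)$ is defined and nilpotent for all $\beta\in{\mathcal U}_1$. There are two possibilities.

First, suppose that ${\mathcal N}(M_{\beta_0})\neq0$ for some $\beta_0\in{\mathcal U}_1$. The function
\[
\Phi(B)=\Tr\left({\mathcal N}(B)^2\right)=\Tr(B^2\Pi(B))-m\,\mu(B)^2
\]
vanishes at $M_\beta$ for all $\beta\in{\mathcal U}_1$. The derivative of $\Tr(B^k\Pi(B))$ in the direction $B'$ is $k\Tr(B^{k-1}\Pi(B)B')$. Hence the derivative of $\Phi$ at $M_{\beta_0}$ is given by $C=2{\mathcal N}(M_{\beta_0})\neq0$. This contradicts Proposition \ref{prop.key}.

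Second, suppose that ${\mathcal N}(M_\beta)=0$ throughout ${\mathcal U}_1$. Since $m\geq2$, there are nonzero vectors $\varphi\in\Ran\Pi(M_{\beta_1})$ and $\ell\in\Ran\Pi(M_{\beta_1})^*$ with $\langle\ell,\varphi\rangle=0$. The function $\Phi(B)=\langle\ell,{\mathcal N}(B)\varphi\rangle$ vanishes at $M_\beta$ for all $\beta\in{\mathcal U}_1$. Since $\ell$ is an eigenvector of $M_{\beta_1}^*$, the derivative of $\Phi$ at $M_{\beta_1}$ is given by $C=\langle\ell,\cdot\,\rangle\varphi\neq0$. Again Proposition \ref{prop.key} is contradicted.

Thus all multipliers in $|\mu|>\rho$ are simple on ${\mathcal U}_1$. Let $\mu_1(\beta),\dots,\mu_k(\beta)$ be the nontrivial ones, with projections $\Pi_1,\dots,\Pi_k$. Suppose that some nonzero polynomial $P$ vanishes at $(\mu_1(\beta),\dots,\mu_k(\beta))$ for all $\beta$ in a nonempty open subset of ${\mathcal U}_1$. Choose $P$ of least degree for this subset. Then some partial derivative of $P$ is nonzero at the multipliers of some $\beta_0$ in the subset. The function $\Phi=P(\mu_1,\dots,\mu_k)$ is holomorphic near $M_{\beta_0}$, and its derivative is given by
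\[
C=\sum_{i=1}^k(\partial_iP)(\mu_1,\dots,\mu_k)\,\Pi_i\neq0.
\]
This too contradicts Proposition \ref{prop.key}. Each nonzero polynomial in the $\mu_i$ is therefore nonzero on a dense open subset of ${\mathcal U}_1$. Property $(S_n)$ involves only finitely many such polynomials, so the proof is complete.
\end{proof}

\section{Periodic Orbits and Connecting Orbits}\label{sec.proofs}

We can now prove the two theorems, beginning with the second. The passage from a single orbit to all orbits follows the classical pattern \cite{Peixoto}.

\begin{proof}[Proof of Theorem \ref{thm.simple}]
Let ${\mathcal P}_n(f)$ be the set of pairs $(z,T)\in X\times[1/n,n]$ such that $S_f(T)z=z$ and
\[
\|S_f(t)z\|\leq n,\qquad \|S_f(t)z-z\|\geq\tfrac1n\min(t,T-t)\qquad(0\leq t\leq T).
\]
The last condition makes $T$ the least period. Every periodic orbit is an embedded $C^1$ curve, so it is represented in some ${\mathcal P}_n(f)$. If $f_i\to f$ and $(z_i,T_i)\in{\mathcal P}_n(f_i)$, then a subsequence converges to a point of ${\mathcal P}_n(f)$, by the compactness recalled in section \ref{sec.linear}. It follows that
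\[
{\mathcal G}_n=\{f:\text{every orbit represented in }{\mathcal P}_n(f)\text{ has property }(S_n)\}
\]
is open. Every $f\in\bigcap_n{\mathcal G}_n$ satisfies the conclusion of the theorem, so it remains to show that ${\mathcal G}_n$ is dense.

We first make the multiplier $1$ simple. Let $f$ be admissible. For a family $f_s=f+\sum s_ig_i$, with finitely many smooth $g_i$, consider
\[
F(z,T,s)=S_{f_s}(T)z-z.
\]
At a point of ${\mathcal P}_n(f)$ we have $\partial_zF=M-1$, which is Fredholm of index zero. By \eqref{eq.gh}, the derivative of $F$ in the direction $g^h$ is $\int_0^TE(T,t)h(t)\,dt$. Suppose that $\ell\in X^*$ annihilates all these vectors and also $\Ran(M-1)$. Then $E(T,t)^*\ell$ vanishes on $Q'$. Theorem \ref{thm.uc} gives $M^*\ell=0$, and so $\ell=M^*\ell=0$. Thus finitely many $g_i$ make $dF$ surjective at the given point. By compactness, one finite family does so on a neighborhood of ${\mathcal P}_n(f)\times\{0\}$.

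In this neighborhood $F^{-1}(0)$ is a smooth manifold of finite dimension, and for small $s$ it contains ${\mathcal P}_n(f_s)\times\{s\}$. By Sard's theorem, its projection to the $s$ variables has arbitrarily small regular values. For such an $s$, every point of ${\mathcal P}_n(f_s)$ satisfies
\[
\Ran(M-1)+\R\,u_t(0)=X.
\]
Since $u_t(0)\in\ker(M-1)$ and the index is zero, this kernel is spanned by $u_t(0)$, and $u_t(0)\notin\Ran(M-1)$. Hence $1$ is a simple multiplier.

By the implicit function theorem and compactness, ${\mathcal P}_n(f_s)$ now represents finitely many orbits. For $f'$ in a small neighborhood of $f_s$, each has a unique continuation with nearby least period, for which $1$ is still simple. These continuations contain all of ${\mathcal P}_n(f')$. For each continuation, the set of $f'$ for which it has property $(S_n)$ is open. It is dense in the neighborhood by Propositions \ref{prop.admissible} and \ref{prop.split}. Intersecting these finitely many sets, we find elements of ${\mathcal G}_n$ arbitrarily close to $f_s$. Since admissible maps are dense, so is ${\mathcal G}_n$.
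\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ks}]
A nontrivial multiplier $\mu$ of modulus one either equals $-1$, or satisfies $\mu\overline\mu=1$ with $\overline\mu$ a different multiplier. Both are excluded by Theorem \ref{thm.simple}. Thus all periodic orbits are generically hyperbolic.

For equilibria the argument is standard, and we include it for completeness. The set of $f$ whose equilibria of norm at most $n$ are all hyperbolic is open, by compactness. To prove density, take $f$ smooth. The map $e\mapsto D\Delta e+f(x,Je)$, from the domain of $D\Delta$ to $L^p$, is Fredholm of index zero. Adding a finite sum $\sum s_ih_i(x)$ with $h_i\in C_0^\infty(\Omega)$ makes it a submersion along the compact set of these equilibria. By Sard's theorem we may assume that their linearizations are invertible. They are then finite in number and persist under perturbation, so we may treat them one at a time.

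Let $e$ be one of them, with linearization $L$. Let $\Pi\neq0$ be the Riesz projection for the finitely many imaginary eigenvalues of $L$. Choose $\chi\in C_0^\infty(\Omega;[0,1])$ equal to one on so large a set that $\Tr(\chi\Pi)$ is close to $\rank\Pi$. Adding $s\chi(x)(u-e(x))$ to $f$ preserves $e$ and replaces $L$ by $L+s\chi$. The sum of the eigenvalues issuing from the imaginary axis has derivative $\Tr(\chi\Pi)$ at $s=0$. So at least one of them leaves the axis for small $s>0$. After finitely many such steps $e$ is hyperbolic.

We turn to connecting orbits; for scalar equations this part is the theorem of \cite{BJR}. Let $\Gamma^\pm$ be hyperbolic critical elements for some $f_0$. Let $\Theta^\pm_f$ be $S_f(1)$ if $\Gamma^\pm$ is an equilibrium, and the return map to a transverse hyperplane if it is periodic. We apply the invariant manifold theorem with parameters to the hyperbolic fixed points of these maps (see \cite{Ruelle}). For $f$ in a neighborhood ${\mathcal V}$ of $f_0$, it gives a local unstable manifold $W^u(f)$ for $\Theta^-_f$, of finite dimension, and a local stable manifold $W^s(f)$ for $\Theta^+_f$, of finite codimension. They are graphs over small fixed closed balls, and they extend to slightly larger balls. The graphs are jointly $C^1$ in the point and in $f$, and are $C^\infty$ on finite-dimensional affine families of smooth $f$. By the Lindel\"of property, countably many such constructions account for all pairs of hyperbolic critical elements of all $f$. It is therefore enough to treat one.

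A connecting orbit between the continuations of $\Gamma^\pm$ has $u(0)=z\in W^u(f)$ and $u(\tau)\in W^s(f)$ for some $\tau\geq1$, after a shift of time. It is transverse exactly when the map
\[
\Psi_f(z,\tau)=S_f(\tau)z,\qquad z\in W^u(f),
\]
is transverse to $W^s(f)$ at $(z,\tau)$. This condition does not change when $z$ is moved backward by the iteration of $\Theta_f^-$, which is invertible on $W^u(f)$. Nor does it change when the end point is moved forward by the iteration of $\Theta_f^+$. Indeed, put
\[
Z(\tau)=T_{u(\tau)}W^s(f)+\R\,u_t(\tau).
\]
If $\tau'$ is the time of a later iterate, then
\begin{equation}\label{eq.normal}
E(\tau',\tau)\ \text{ induces an isomorphism }\ X/Z(\tau)\to X/Z(\tau'),
\end{equation}
because each iterate acts on these quotients by a map close to the unstable part of $d\Theta^+_f$ at its fixed point.

Let ${\mathcal K}_n(f)$ be the set of $(z,\tau)\in W^u(f)\times[1,n]$ such that $\Psi_f(z,\tau)\in W^s(f)$ and $\|S_f(t)z\|\leq n$ for $0\leq t\leq\tau$. It is compact and upper semicontinuous in $f$. Hence the set ${\mathcal E}_n$ of $f\in{\mathcal V}$ for which transversality fails somewhere on ${\mathcal K}_n(f)$ is relatively closed. We must show that it has empty interior.

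Let $f\in{\mathcal V}$ be admissible, and now write $\Gamma^\pm$ for the continued critical elements of $f$. For a finite family $f_s=f+\sum s_ig_i$, set
\[
{\bf W}^u=\{(z,s):z\in W^u(f_s)\},\qquad {\bf W}^s=\{(z,s):z\in W^s(f_s)\},
\]
and define ${\bf\Psi}(z,s,\tau)=(S_{f_s}(\tau)z,s)$ for $(z,s)\in{\bf W}^u$. Suppose that ${\bf\Psi}$ is transverse to ${\bf W}^s$ at the points with $s=0$ and $(z,\tau)\in{\mathcal K}_n(f)$. Then Sard's theorem, applied to the projection of ${\bf\Psi}^{-1}({\bf W}^s)$ to the $s$ variables, gives arbitrarily small $s$ with $f_s\notin{\mathcal E}_n$. Transversality of ${\bf\Psi}$ is an open condition, and it is preserved when the family is enlarged. By compactness, it suffices to find a suitable family for each single $(z,\tau)\in{\mathcal K}_n(f)$.

If the orbit $u$ through $z$ is itself a critical element, transversality follows from hyperbolicity. Otherwise $u$ is a connecting orbit, and we apply Proposition \ref{prop.box} with $I_0=(\tau,\tau+1)$. Let $\tau'>\tau+1$ be the time of a later iterate. We claim that the vectors
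\[
V_h=\int_\tau^{\tau'}E(\tau',t)h(t)\,dt,\qquad h\in C_0^\infty(Q';\R^N),
\]
span $X/Z(\tau')$. If $\ell$ annihilates $Z(\tau')$ and every $V_h$, then $E(\tau',t)^*\ell$ vanishes on $Q'$. Theorem \ref{thm.uc} gives $E(\tau',\tau)^*\ell=0$, and so $\ell=0$ by \eqref{eq.normal}. This proves the claim.

Choose finitely many $h_i$ for which the $V_{h_i}$ span $X/Z(\tau')$, and put $g_i=g^{h_i}$. By \eqref{eq.normal}, they continue to span when $\tau'$ is replaced by the time of any later iterate. The $g_i$ have compact supports disjoint from $j\Gamma^\pm$, so the semiflow near $\Gamma^\pm$ does not depend on $s$. Near $\Gamma^\pm$, the manifolds ${\bf W}^u$ and ${\bf W}^s$ are therefore the products of $W^u(f)$ and $W^s(f)$ with the parameter space. Move the initial point backward and the end point forward until they lie in these product regions. As for $\Psi_f$, this does not affect the transversality of ${\bf\Psi}$. By \eqref{eq.gh}, the derivative of the end point with respect to $s_i$ is now $V_{h_i}$. Hence ${\bf\Psi}$ is transverse to ${\bf W}^s$ at this point. Thus ${\mathcal E}_n$ is nowhere dense, and the theorem follows.
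\end{proof}

It remains to pass to the Whitney topology. In both proofs the exceptional $f$ lie in countably many nowhere dense sets. Membership in each set depends only on the restriction of $f$ to some compact set $K\subset\overline\Omega\times\R^\nu$, provided that we choose the neighborhoods ${\mathcal V}$ to be of this form. The same is then true of the complement ${\mathcal G}$ of the closure of such a set. The set ${\mathcal G}$ is open in the Whitney topology, which is the finer one. Given $f$, choose $f_i\in{\mathcal G}$ converging to $f$ on compact sets, and a smooth compactly supported function $\chi$ equal to one on $K$. Then $f+\chi(f_i-f)$ belongs to ${\mathcal G}$ and tends to $f$ in the Whitney topology. So ${\mathcal G}$ is also dense, and both theorems hold for this topology as well.

\end{document}
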